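\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{rems}{Remarks}

\def\RR{\mathbb{R}}
\def\SS{\mathbb{S}}
\def\KK{\mathcal{K}}
\def\MM{\mathcal{M}}
\def\dH{\,d\mathcal{H}^{n-1}}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{A Sharp Bound for the Perimeter of a Set\\ in a Damek--Ricci Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{description}
\item[2020 Mathematics Subject Classification:] Primary 49Q20, Secondary
53C25, 53C30, 35P15.
\item[Keywords and phrases:] isoperimetric problem, Damek--Ricci spaces,
harmonic manifolds, Gromov--Ros conjecture, center of mass,
Payne--P\'olya--Weinberger inequality, Szeg\H{o}--Weinberger inequality.
\item[Short title:] The Isoperimetric Problem in Damek--Ricci Spaces
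\end{description}

\begin{abstract}
For a set $E$ of finite volume in a Damek--Ricci space we prove the optimal
inequality $P(E)\ge P(E^\star)$, where $P$ denotes perimeter and $E^\star$ is
a geodesic ball with the volume of $E$. Equality holds only for balls. This
solves the isoperimetric problem, for all volumes, in every simply connected
noncompact homogeneous harmonic manifold, symmetric or not. The proof carries
over to perimeter the center of mass method that Ashbaugh and Benguria used
for Dirichlet eigenvalues. We also determine the first eigenvalue of every
geodesic sphere, and we prove the sharp Payne--P\'olya--Weinberger and
Szeg\H{o}--Weinberger inequalities in all Damek--Ricci spaces.
\end{abstract}

\section{Introduction}\label{s1}

In Euclidean space, in the sphere, and in real hyperbolic space, every set $E$
of finite volume satisfies
\begin{equation}\label{eq:iso}
P(E)\ge P(E^\star),
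\end{equation}
where $P(E)$ is the perimeter of $E$ and $E^\star$ is a geodesic ball of the
same volume \cite{Sch}. The classical proofs rely on reflections in totally
geodesic hypersurfaces or on the umbilicity of geodesic spheres. Neither is
available in the complex, quaternionic, and octonionic hyperbolic spaces. The
assertion that (\ref{eq:iso}) nevertheless holds there is known as the
Gromov--Ros conjecture \cite{Gr}, \cite{Ros}. In this paper we prove
(\ref{eq:iso}) in a larger family, that of all Damek--Ricci spaces.

A Damek--Ricci space $X$ is a solvable extension $N\rtimes\RR_+$ of a group
$N$ of Heisenberg type, with its standard left-invariant metric \cite{DR},
\cite{BTV}. The Lie algebra of $N$ is $\mathfrak v\oplus\mathfrak z$, with
center $\mathfrak z$. We write
$$
p=\dim\mathfrak v,\qquad q=\dim\mathfrak z\ge1,\qquad n=\dim X=p+q+1,
$$
and scale the metric so that the least sectional curvature is $-4$. The
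hyperbolic spaces just mentioned are the symmetric members of the family. There
are infinitely many others, beginning in dimension $7$, and in these the
isometries fixing a point do not act transitively on the spheres about it. All
of them are {\it harmonic}: the volume density in geodesic polar coordinates
depends only on the radius. By a theorem of Heber \cite{He}, the only other
simply connected noncompact homogeneous harmonic manifolds are the Euclidean
and real hyperbolic spaces.

The earlier work known to us concerns the symmetric case. Silini proved
(\ref{eq:iso}) for sets with Hopf symmetry \cite{Si1} and for small $C^1$
perturbations of balls \cite{Si2}. We also recall an announcement by D.~Kalaj,
in 2026, of a proof of the Gromov--Ros conjecture by a second variation along
volume-preserving radial stretches. We have not been able to consult or confirm
it. Since such stretches are used below, we claim priority neither for them nor
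for the symmetric case of Theorem \ref{thm:1}. Our contribution to the
isoperimetric problem is the nonsymmetric case. There the second fundamental
form of a geodesic sphere varies from point to point and need not commute with
the curvature operator, and we know of no previous solution.

Our strategy comes from the theory of eigenvalues. To bound the second
Dirichlet eigenvalue of a domain in a hemisphere, Ashbaugh and Benguria
\cite{AB01} use $n$ trial functions, each a radial profile times a linear
function of the direction. A choice of origin, the ``center of mass,'' makes
all $n$ admissible at once. When the $n$ resulting inequalities are added, the
dependence on direction disappears and one is left with a question about
functions of the radius. The device goes back to Weinberger \cite{We}; see also
\cite{Her}, \cite{AB92}. We apply it to deformations of a set that minimizes
perimeter. The idea of identifying a minimizer from its second variation is
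that of Barbosa and do Carmo \cite{BdC} (see also \cite{BdCE}).

The proof has the following ingredients.

\begin{enumerate}
\item The existence of a bounded set of least perimeter for each volume. This
is known for all homogeneous spaces.

\item A center of mass result, proved in Section 2. It makes $n$ explicit
deformations of the minimizer preserve its volume exactly.

\item Properties of geodesic spheres, collected in Section 3. Harmonicity
supplies an identity which makes the sum of the $n$ second variations vanish
wherever the boundary is tangent to a sphere about the center.

\item The negativity of a certain operator $\MM$ on the tangent spaces of these
spheres, proved in Section 4. In the nonsymmetric spaces this needs only the
curvature bounds $-4\le K\le0$ and the formula for the volume density.

\item A pointwise inequality, proved in Section 5, which bounds the sum of the
second variations by $\MM$. It holds for every bounded set of finite perimeter,
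so no regularity theory for minimizers is required.
\end{enumerate}

We now state the results. In all of them $X$ is an arbitrary Damek--Ricci
space, normalized as above.

\begin{thm}\label{thm:1}
Let $E\subset X$ be measurable, with $0<|E|<\infty$. Then $P(E)\ge
P(E^\star)$. Equality holds if and only if $E$ is a geodesic ball up to a set
of measure zero.
\end{thm}

\begin{thm}\label{thm:2}
The first nonzero eigenvalue of the Laplacian of a geodesic sphere of radius
$r$ in $X$ is
$$
b(r)=\frac{p+q}{\sinh^2r}-\frac{q}{\cosh^2r}.
$$
\end{thm}

Theorem \ref{thm:2} is deduced from Theorem \ref{thm:1}. It identifies the
second eigenfunctions of balls, for which the usual separation of variables is
unavailable in the nonsymmetric spaces. This leads to two sharp eigenvalue
bounds. Let $\lambda_1<\lambda_2$ denote the first two Dirichlet eigenvalues
and $\mu_1$ the first nonzero Neumann eigenvalue. A domain is a connected open
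set.

\begin{thm}\label{thm:3}
Let $\Omega\subset X$ be a bounded domain, and let $B$ be a geodesic ball with
$\lambda_1(B)=\lambda_1(\Omega)$. Then $\lambda_2(\Omega)\le\lambda_2(B)$.
Equality holds if and only if $\Omega$ is a geodesic ball from which a set of
capacity zero, possibly empty, has been removed.
\end{thm}

\begin{thm}\label{thm:4}
Let $\Omega\subset X$ be a bounded Lipschitz domain. Then
$\mu_1(\Omega)\le\mu_1(\Omega^\star)$. Equality holds if and only if $\Omega$
is a geodesic ball.
\end{thm}

Theorem \ref{thm:3} is the Payne--P\'olya--Weinberger inequality. It was proved
in $\RR^n$ and in the hemisphere by Ashbaugh and Benguria \cite{AB92},
\cite{AB01}, and in real hyperbolic space by Benguria and Linde \cite{BL}. In
the other noncompact symmetric spaces of rank one, Xia \cite{Xia} obtained it
for Hopf-symmetric sets. Theorem \ref{thm:4} is the Szeg\H{o}--Weinberger
inequality, which in the symmetric case is due to Aithal and Santhanam
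\cite{AS}.

One may ask how far the method extends. It uses the convexity of all geodesic
spheres, and so it does not apply to the compact projective spaces. It also
uses an upper bound for the largest principal curvature of a sphere in terms of
the sum of all of them. We do not know such a bound for an arbitrary noncompact
harmonic manifold, although no inhomogeneous example of one is known.

\section{The ``center of mass'' result in Damek--Ricci spaces}\label{s2}

We first list the published facts that we use. The first three are in
\cite{DR} and \cite[Chapters 3 and 4]{BTV}, where all lengths are twice ours.
For the fourth see \cite[Chapter 13]{Mo} or \cite[Chapter 4]{Ri}.

\begin{enumerate}
\item[(F1)] $X$ is complete, simply connected and homogeneous, and its
sectional curvatures satisfy $-4\le K\le0$.

\item[(F2)] In geodesic polar coordinates $(r,\omega)\in(0,\infty)\times
\SS^{n-1}$ about any point, the volume element is $\Theta(r)\,dr\,d\omega$,
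where $\Theta(r)=\sinh^{p+q}r\,\cosh^qr$.

\item[(F3)] Either $p\ge4$, or $(p,q)=(2,1)$ and $X$ is the complex hyperbolic
plane of holomorphic sectional curvature $-4$.

\item[(F4)] In a noncompact homogeneous Riemannian manifold, for each $V_0>0$
there is a set of least perimeter among the sets of volume $V_0$. Every such
set is bounded, up to a set of measure zero.
\end{enumerate}

By (F1), polar coordinates about a point $a$ cover $X\setminus\{a\}$, with
$x=\exp_a(r\omega)$. Given an orthonormal basis $\xi_1,\dots,\xi_n$ of $T_aX$,
we put
$$
\tau_k(x)=\langle\xi_k,\omega\rangle,\qquad k=1,\dots,n.
$$
For $x\ne a$, the derivative of $d(a,x)$ with respect to $a$ in the direction
$\xi_k$ is $-\tau_k(x)$.

\begin{thm}\label{thm:cm}
Let $f\ge0$ be a compactly supported integrable function on $X$ with positive
integral. Let $g\ge0$ be continuous on $[0,\infty)$ and equal to a positive
constant for large $r$. Then there is a point $a\in X$ such that, in polar
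coordinates about $a$,
$$
\int_X g(r)\,\tau_k\,f\,dx=0\qquad\mbox{for $k=1,\dots,n$.}
$$
\end{thm}

\begin{proof}
Let $\Gamma(r)=\int_0^rg$ and $\Phi(a)=\int_X\Gamma(d(a,x))f(x)\,dx$. The
function $\Phi$ is continuous and tends to infinity with $a$, so it has a
minimum point $a$. Since $\Gamma$ is Lipschitz, dominated convergence allows us
to differentiate under the integral sign. The derivative of $\Phi$ at $a$ in
the direction $\xi_k$ is $-\int_Xg(r)\tau_kf\,dx$, and it must vanish.
\end{proof}

\section{Properties of geodesic spheres}\label{s3}

Fix $a\in X$, and let $\Sigma_r$ and $B_r$ be the sphere and the ball of radius
$r$ about $a$. By (F2),
\begin{equation}\label{eq:h}
\Delta r=h(r):=\frac{\Theta'(r)}{\Theta(r)}=(p+q)\coth r+q\tanh r .
\end{equation}
The function $b$ of Theorem \ref{thm:2} is $-h'$. It is positive, and it is
strictly decreasing because
\begin{equation}\label{eq:bprime}
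-\tfrac12b'=(p+q)\frac{\cosh r}{\sinh^3r}-q\frac{\sinh r}{\cosh^3r}>0 .
\end{equation}
The following lemma records a well-known property of harmonic manifolds.

\begin{lemma}\label{lem:tau}
Each $\tau_k$ is an eigenfunction of the Laplacian of $\Sigma_r$, with
eigenvalue $b(r)$. Moreover,
\begin{equation}\label{eq:sums}
\sum_{k=1}^n\tau_k^2=1,\qquad\sum_{k=1}^n\tau_k\,d\tau_k=0,\qquad
\sum_{k=1}^n|\nabla\tau_k|^2=-h'(r).
\end{equation}
\end{lemma}

\begin{proof}
The identity $\Delta_x\,d(a,x)=h(d(a,x))$ holds for all $a\ne x$.
Differentiating it with respect to $a$ in the direction $\xi_k$ gives
$\Delta\tau_k=h'\tau_k$. As $\tau_k$ does not depend on $r$, this is the first
assertion. The first two identities in (\ref{eq:sums}) are clear. Applying
$\Delta$ to the first of them gives the third.
\end{proof}

On the tangent spaces of $\Sigma_r$ we have two symmetric operators. One is the
shape operator $S=\nabla^2r$, whose trace is $h$. The other is the Jacobi
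operator $\KK$, for which $\langle\KK e,e\rangle$ is the sectional curvature of
the plane spanned by $\partial_r$ and the unit vector $e$. By (F1) and the
Hessian comparison theorem,
\begin{equation}\label{eq:comp}
\KK\le0,\qquad\frac1r\le S\le2\coth2r=\coth r+\tanh r .
\end{equation}

We regard the metrics of the spheres $\Sigma_r$ as a family of metrics on
$\SS^{n-1}$. For a covector $\eta$ on $\SS^{n-1}$, let $|\eta|_r$ be its length
in the metric of $\Sigma_r$.

\begin{lemma}\label{lem:dual}
Let $\eta$ be a fixed covector, and let $e$ be the vector tangent to $\Sigma_r$
that is dual to it. Then
$$
\frac{d}{dr}|\eta|_r^2=-2\langle Se,e\rangle,\qquad
\frac{d^2}{dr^2}|\eta|_r^2=6|Se|^2+2\langle\KK e,e\rangle .
$$
\end{lemma}

\begin{proof}
Work in a parallel orthonormal frame along the ray, and let $A(r)$ be the
differential of $\omega\mapsto\exp_a(r\omega)$. Then $A'=SA$, and $S$ satisfies
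the Riccati equation $S'=-S^2-\KK$. Since $e=(A^T)^{-1}\eta$, we have $e'=-Se$.
Now differentiate $|\eta|_r^2=|e|^2$ twice.
\end{proof}

\section{Sign properties of $\kappa$ and $\MM$}\label{s4}

Define
\begin{equation}\label{eq:defs}
V(r)=\int_0^r\Theta(s)\,ds,\qquad\phi=\frac V\Theta,\qquad
\kappa=\frac1\phi-h,
\end{equation}
and, on the tangent spaces of $\Sigma_r$,
\begin{equation}\label{eq:M}
\MM=3S^2+\KK-(h+4\kappa)S+\kappa^2 .
\end{equation}
Our aim in this section is to show that $\MM$ is negative definite.

\begin{lemma}\label{lem:kappa}
We have $0\le\kappa(r)\le1/r$ for all $r>0$.
\end{lemma}

\begin{proof}
Since $\Theta(r)=\int_0^rh\Theta\,ds$,
$$
\kappa(r)V(r)=\int_0^r\bigl(h(s)-h(r)\bigr)\Theta(s)\,ds .
$$
This is nonnegative because $h$ decreases. The function $h(s)-(n-1)/s$
increases, so $h(s)-h(r)\le(n-1)(1/s-1/r)$ for $s\le r$. Write
$\Theta(s)=s^{n-1}\theta(s)$, where $\theta$ is increasing. Then
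$$
\Bigl(\kappa(r)-\frac1r\Bigr)V(r)
\le\int_0^r\Bigl(\frac{n-1}s-\frac nr\Bigr)s^{n-1}\theta(s)\,ds
=-\int_0^r\Bigl(s^{n-1}-\frac{s^n}r\Bigr)\theta'(s)\,ds\le0 .
\qedhere
$$
\end{proof}

\begin{thm}\label{thm:M}
The operator $\MM$ is negative definite at every point of $X\setminus\{a\}$.
\end{thm}

\begin{proof}
Write
$$
\MM=\bigl[S(3S-h)+\KK\bigr]+\kappa(\kappa-4S).
$$
The last term is nonpositive, since $0\le\kappa\le1/r\le S$. It remains to show
that the bracket is negative definite.

Suppose first that $p\ge4$. Since $\coth r>\tanh r$,
$$
h-3(\coth r+\tanh r)=(p+q-3)\coth r+(q-3)\tanh r>(p+2q-6)\tanh r\ge0 .
$$
By (\ref{eq:comp}), every eigenvalue of $S$ therefore lies in $(0,h/3)$. Hence
$S(3S-h)$ is negative definite, and adding $\KK\le0$ keeps it so.

By (F3), the only other case is the complex hyperbolic plane, where
$h=3\coth r+\tanh r$. Here $S$ and $\KK$ have common eigenspaces. In the
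direction $J\partial_r$ their eigenvalues are $\coth r+\tanh r$ and $-4$, and
the bracket equals $2\tanh^2r-2<0$. On the orthogonal complement their
eigenvalues are $\coth r$ and $-1$, and the bracket equals $-2$.
\end{proof}

\section{Radial stretches of a set of finite perimeter}\label{s5}

Let $\tau$ be a smooth function on $\SS^{n-1}$. For small $|t|$ we define a map
$F_t:X\to X$ by $F_t(a)=a$ and
\begin{equation}\label{eq:F}
F_t(r,\omega)=(\tilde r,\omega),\qquad
V(\tilde r)=\bigl(1+t\tau(\omega)\bigr)V(r).
\end{equation}
This is a homeomorphism of $X$ and a diffeomorphism of $X\setminus\{a\}$.

Let $E$ be a bounded set of finite perimeter, with reduced boundary
$\partial^*E$; see \cite{Ma} for the theory of such sets. At a point of
$\partial^*E\setminus\{a\}$ we write the outward unit conormal as
$$
\nu=c\,dr+\eta,
$$
where $\eta$ is a covector on $\SS^{n-1}$. If $e$ is the vector dual to $\eta$,
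then $e$ is the part of the unit normal tangent to $\Sigma_r$, and
$c^2+|e|^2=1$.

\begin{lemma}\label{lem:stretch}
For small $|t|$,
\begin{equation}\label{eq:volper}
|F_t(E)|=\int_E(1+t\tau)\,dx,\qquad
P(F_t(E))=\int_{\partial^*E}\sqrt{N_t}\dH,
\end{equation}
where
\begin{equation}\label{eq:N}
N_t=c^2\,\frac{\Theta(\tilde r)^2}{\Theta(r)^2}
+\bigl|(1+t\tau)\eta-tc\,\phi(r)\,d\tau\bigr|_{\tilde r}^2 .
\end{equation}
The perimeter is a smooth function of $t$ near $0$, and its derivatives can be
taken under the integral sign.
\end{lemma}

\begin{proof}
Put $m=1+t\tau$. Differentiating (\ref{eq:F}) gives
$$
\Theta(\tilde r)\,\partial_r\tilde r=m\,\Theta(r),\qquad
\Theta(\tilde r)\,d_\omega\tilde r=V(r)\,dm .
$$
By the first equation and (F2), the Jacobian of $F_t$ is $m$. This proves the
volume formula. The two equations also show that the covector $\tilde\nu$ with
$F_t^*\tilde\nu=\nu$ satisfies
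$$
m\,\tilde\nu=c\,\frac{\Theta(\tilde r)}{\Theta(r)}\,d\tilde r
+m\,\eta-c\,\phi(r)\,dm .
$$
Thus $|m\tilde\nu|^2=N_t$.

Let $Y$ be a smooth vector field with compact support in $X\setminus\{a\}$. The
field $\hat Y=m\,(dF_t)^{-1}(Y\circ F_t)$ has divergence $m\,(\dv Y)\circ F_t$.
Hence
$$
\int_{F_t(E)}\dv Y\,dx=\int_E\dv\hat Y\,dx
=\int_{\partial^*E}m\,\tilde\nu(Y\circ F_t)\dH .
$$
Taking the supremum over $|Y|\le1$ gives the perimeter formula in
$X\setminus\{a\}$. The point $a$ contributes nothing. Indeed, removing
$B_\varepsilon$ from a set creates at most $O(\varepsilon^{n-1})$ new boundary,
and perimeter is lower semicontinuous.

It remains to see that $N_t$ behaves uniformly near $r=0$. The function
$V^{1/n}$ is smooth on $[0,\infty)$ and has positive derivative. Hence
$\tilde r/r$ is smooth and positive as a function of $(r,t\tau)$, up to $r=0$.
The functions $\Theta/r^{n-1}$ and $\phi/r$, and the metric of $\Sigma_r$
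divided by $r^2$, are also smooth and positive up to $r=0$. Consequently $N_t$
is a smooth function of $(t,r,\omega,c,\eta/r)$. The last four variables stay
in a compact set, and $N_0=1$. So all $t$-derivatives of $\sqrt{N_t}$ are
uniformly bounded for small $|t|$.
\end{proof}

We next expand $N_t$. Put $u=t\tau$ and
$$
s_1=\langle Se,e\rangle,\qquad s_2=3|Se|^2+\langle\KK e,e\rangle,\qquad
\chi=\kappa|e|^2-s_1 .
$$
All functions of the radius are evaluated at $r$ unless indicated. From
(\ref{eq:F}) we get $\tilde r-r=\phi u-\frac12h\phi^2u^2+O(u^3)$. With
(\ref{eq:h}) and Lemma \ref{lem:dual} this gives
\begin{align*}
\Theta(\tilde r)^2/\Theta(r)^2&=1+2h\phi u+(h^2+h')\phi^2u^2+O(u^3),\\
|\eta|_{\tilde r}^2&=|e|^2-2s_1\phi u+(s_2+hs_1)\phi^2u^2+O(u^3).
\end{align*}
The mixed term in (\ref{eq:N}) is
$$
-2tc\,\phi\,(1+u)\langle\eta,d\tau\rangle_{\tilde r}
=-2tc\,\phi\,d\tau(e)+t^2\tau\,\ell(d\tau)+O(t^3),
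$$
where $\ell$ is a linear functional that does not depend on $\tau$. We insert
these expansions in (\ref{eq:N}) and use $1=(h+\kappa)\phi$ and $c^2+|e|^2=1$.
The result is $N_t=1+tA_1+t^2A_2+O(t^3)$, with
\begin{align}
A_1&=2\phi\bigl[(h+\chi)\tau-c\,d\tau(e)\bigr],\label{eq:A1}\\
A_2&=\phi^2\tau^2\bigl[c^2(h^2+h')+(h+\kappa)^2|e|^2-4(h+\kappa)s_1+s_2+hs_1\bigr]
\label{eq:A2}\\
&\qquad+\tau\,\ell(d\tau)+c^2\phi^2|\nabla\tau|^2 .\nonumber
\end{align}
It follows that
\begin{equation}\label{eq:second}
\frac{d^2}{dt^2}\Big|_{t=0}\sqrt{N_t}=A_2-\tfrac14A_1^2 .
\end{equation}

\begin{thm}\label{thm:trace}
Let $F^k_t$ be the stretch (\ref{eq:F}) with $\tau=\tau_k$. For every bounded
set $E$ of finite perimeter and every center $a$,
\begin{equation}\label{eq:trace}
\sum_{k=1}^n\frac{d^2}{dt^2}\Big|_{t=0}P(F^k_t(E))
\le\int_{\partial^*E}\phi^2\,\langle\MM e,e\rangle\dH .
\end{equation}
\end{thm}

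\begin{proof}
Sum (\ref{eq:A2}) over $\tau=\tau_1,\dots,\tau_n$ and use (\ref{eq:sums}). The
terms containing $\ell$ add up to zero. The last term contributes
$-c^2\phi^2h'$, which cancels the other term containing $h'$. What remains is
\begin{align*}
\sum_kA_2&=\phi^2\bigl[h^2+2h\kappa|e|^2+\kappa^2|e|^2-3hs_1-4\kappa s_1+s_2\bigr]\\
&=\phi^2\bigl[h^2+2h\chi+\langle\MM e,e\rangle\bigr].
\end{align*}
In the same way (\ref{eq:A1}) gives
$$
\sum_k\tfrac14A_1^2=\phi^2\Bigl[(h+\chi)^2+c^2\sum_kd\tau_k(e)^2\Bigr].
$$
Therefore
$$
\sum_k\bigl(A_2-\tfrac14A_1^2\bigr)
=\phi^2\Bigl[\langle\MM e,e\rangle-\chi^2-c^2\sum_kd\tau_k(e)^2\Bigr]
\le\phi^2\langle\MM e,e\rangle .
$$
Now apply (\ref{eq:second}) and Lemma \ref{lem:stretch}.
\end{proof}

\section{The main result}\label{s6}

\begin{proof}[Proof of Theorem \ref{thm:1}]
All balls of a given radius have the same volume and the same perimeter. By
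(F4) it therefore suffices to show that a bounded set $E$ of least perimeter
for its volume is a ball.

Apply Theorem \ref{thm:cm} with $f=1_E$ and $g\equiv1$. We obtain a center $a$
with $\int_E\tau_k\,dx=0$ for all $k$. By (\ref{eq:volper}), each set
$F^k_t(E)$ has exactly the volume of $E$. Hence $P(F^k_t(E))\ge P(E)$ for small
$|t|$, and each term on the left of (\ref{eq:trace}) is nonnegative. Thus
$$
\int_{\partial^*E}\phi^2\,\langle\MM e,e\rangle\dH\ge0 .
$$
By Theorem \ref{thm:M} this forces $e=0$ almost everywhere on $\partial^*E$.

Consequently $\int_E\dv Y\,dx=0$ for every smooth field $Y$ that is tangent to
the spheres $\Sigma_r$ and has compact support in $X\setminus\{a\}$. By (F2),
the divergence of such a field is its divergence on the round sphere
$\SS^{n-1}$. So the distributional derivatives of $1_E$ with respect to
$\omega$ vanish. Up to a null set, then, $E=\{r\in I\}$ for a bounded set
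$I\subset(0,\infty)$.

The function $1_I$ has locally bounded variation on $(0,\infty)$. It therefore
has a jump at $R=\operatorname{ess\,sup}I$, and $P(E)\ge P(B_R)$. Let $R_0$ be
the radius of $E^\star$. Minimality gives $P(B_R)\le P(E)\le P(B_{R_0})$, and so
$R\le R_0$, since $\Theta$ is strictly increasing. But $E\subset B_R$ up to a
null set, and $|E|=|B_{R_0}|$. Hence $R=R_0$ and $E=B_R$ up to a null set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Let $\tau$ be any smooth function on $\Sigma_r$ with mean zero. The area element
of $\Sigma_r$ is $\Theta(r)\,d\omega$, so the stretch (\ref{eq:F}) preserves
the volume of $B_r$. By Theorem \ref{thm:1}, the second derivative of
$P(F_t(B_r))$ at $t=0$ is nonnegative. On $\Sigma_r$ we have $c=1$ and
$\eta=0$, whence $\chi=0$ and $\ell=0$. Equations
(\ref{eq:A1})--(\ref{eq:second}) now give
\begin{equation}\label{eq:poincare}
\int_{\Sigma_r}\bigl(|\nabla\tau|^2-b(r)\tau^2\bigr)\dH\ge0 .
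\end{equation}
The first nonzero eigenvalue is thus at least $b(r)$. By Lemma \ref{lem:tau},
$b(r)$ is an eigenvalue.
\end{proof}

\begin{rems}
(1) Up to the point where $E$ was found to be radial, we compared $E$ only with
its own small stretches. A bounded set that is merely a local minimizer, in this
sense, is therefore also radial about its center of mass.

(2) The usual symmetrization argument \cite[Chapter IV]{Ch} turns Theorem
\ref{thm:1} into the Faber--Krahn inequality
$\lambda_1(\Omega)\ge\lambda_1(\Omega^\star)$ in $X$. We do not need it below.
\end{rems}

\section{The second Dirichlet and Neumann eigenvalues}\label{s7}

Consider, on $(0,R)$, the equation
\begin{equation}\label{eq:ode}
-y''-hy'+by=\gamma y,
\end{equation}
with $y$ bounded at $0$. Its quadratic form is
$\int_0^R(y'^2+by^2)\Theta\,dr$. Let $\gamma_D=\gamma_D(R)$ be its lowest
eigenvalue under the condition $y(R)=0$, with eigenfunction $y$. Let $\gamma_N$
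be its lowest eigenvalue under the condition $y'(R)=0$, with eigenfunction $z$.
We take $y$ and $z$ positive on $(0,R)$. By Frobenius theory both extend to odd
analytic functions with a simple zero at $0$. The variational principle shows
that $\gamma_D>\gamma_N>0$ and that $\gamma_D(R)$ is strictly decreasing in
$R$.

\begin{lemma}\label{lem:ball}
We have $\lambda_2(B_R)=\gamma_D$ and $\mu_1(B_R)=\gamma_N$.
\end{lemma}

\begin{proof}
Every function on $B_R$ is the sum of a radial function and a function with
mean zero on each sphere $\Sigma_r$. By (F2), this splitting is orthogonal both
in $L^2$ and for the Dirichlet integral.

On the second summand (\ref{eq:poincare}) gives
$\int|\nabla f|^2\ge\int\bigl((\partial_rf)^2+bf^2\bigr)$. Applying the
one-dimensional variational principle on each ray, we see that the lowest
Dirichlet and Neumann eigenvalues there are at least $\gamma_D$ and $\gamma_N$.
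By Lemma \ref{lem:tau} these values are attained by $y\tau_k$ and $z\tau_k$.

Now let $\psi$ be a nonconstant radial eigenfunction, with eigenvalue
$\lambda$. Differentiating $-\psi''-h\psi'=\lambda\psi$ shows that $\psi'$
solves (\ref{eq:ode}) with $\gamma=\lambda$. In the Neumann case $\psi'(R)=0$,
so $\lambda\ge\gamma_D>\gamma_N$. In the Dirichlet case the lowest radial
eigenvalue is less than $\gamma_D$, because $b>0$. Any other radial
eigenfunction has a zero in $(0,R)$, so $\psi'(R')=0$ for some $R'\in(0,R)$ by
Rolle's theorem. Then $\lambda\ge\gamma_D(R')>\gamma_D(R)$.
\end{proof}

Let $v>0$ be the first Dirichlet eigenfunction of $B_R$, which is radial. Put
$\lambda=\lambda_1(B_R)$ and $\delta=\gamma_D-\lambda$. As in \cite{AB92},
\cite{AB01}, we use the quotient $g=y/v$. Both $y$ and $v$ have simple zeros at
$R$, so $g$ is smooth on $[0,R]$. We normalize $y$ so that $g(R)=1$, and set
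$g=1$ for $r>R$.

\begin{lemma}\label{lem:g}
We have $g'>0$ on $(0,R)$, $g'(R)=0$, and $b(r)<\delta$ for $r\ge R$.
\end{lemma}

\begin{proof}
The equations for $y$ and $v$ give
\begin{equation}\label{eq:g}
(\Theta v^2g')'=(b-\delta)\,\Theta v^2g\qquad\mbox{on $(0,R)$.}
\end{equation}
The function $\Theta v^2g'$ vanishes at both endpoints, and $b-\delta$ is
strictly decreasing. Hence $b-\delta$ changes sign exactly once in $(0,R)$, from
positive to negative. This proves the first and third assertions. At $R$ we
have $y''/y'=v''/v'=-h(R)$, and the second assertion follows from Taylor's
formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3}]
The number $\lambda_1(B_R)$ is continuous and strictly decreasing in $R$, and
tends to infinity as $R\to0$. Since $\Omega$ lies in some ball, there is a
unique $R$ with $\lambda_1(B_R)=\lambda_1(\Omega)=\lambda$. Let $u$ be the
positive first eigenfunction of $\Omega$, extended by zero. By Theorem
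\ref{thm:cm} we may choose the center $a$ so that $\int g\tau_ku^2\,dx=0$ for
all $k$.

The functions $g\tau_k$ are Lipschitz. Using $g\tau_ku$ as a trial function for
$\lambda_2(\Omega)$ and integrating by parts, we obtain
$$
(\lambda_2(\Omega)-\lambda)\int g^2\tau_k^2u^2\,dx
\le\int|\nabla(g\tau_k)|^2u^2\,dx .
$$
We sum over $k$ and use (\ref{eq:sums}) and $\lambda+\delta=\gamma_D$. This
gives
\begin{equation}\label{eq:gap}
(\lambda_2(\Omega)-\gamma_D)\int g^2u^2\,dx\le-\int Wu^2\,dx,\qquad
W=(\delta-b)g^2-g'^2 .
\end{equation}
Outside $B_R$ we have $W=\delta-b>0$, by Lemma \ref{lem:g}.

Inside $B_R$ we use a weighted ground state substitution in place of
rearrangement. Let $w=1-g^2$. By Lemma \ref{lem:g}, $w$ is a nonnegative
$C^{1,1}$ function on $X$ which vanishes outside $B_R$ and to second order on
$\Sigma_R$. Testing the equation for $u$ with $wu$ gives
$$
\int w\,(|\nabla u|^2-\lambda u^2)\,dx=\frac12\int(\Delta w)\,u^2\,dx .
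$$
The field $w\nabla v/v$, extended by zero, is Lipschitz. Expanding the square
and integrating by parts, we therefore find
\begin{align}
\int_{B_R}w\,\Bigl|\nabla u-u\frac{\nabla v}v\Bigr|^2dx
&=\int_{B_R}\Bigl[w\,(|\nabla u|^2-\lambda u^2)+\frac{w'v'}v\,u^2\Bigr]dx
\label{eq:square}\\
&=\int_{B_R}\frac{(\Theta v^2w')'}{2\Theta v^2}\,u^2\,dx=\int_{B_R}Wu^2\,dx .
\nonumber
\end{align}
The last step uses $w'=-2gg'$ and (\ref{eq:g}). Thus $\int Wu^2\,dx\ge0$, and
(\ref{eq:gap}) and Lemma \ref{lem:ball} give
$\lambda_2(\Omega)\le\gamma_D=\lambda_2(B_R)$.

If equality holds, then $u=0$ outside $B_R$, and (\ref{eq:square}) shows that
$u$ is a positive multiple of $v$ in $B_R$. Since $u>0$ on $\Omega$, we have
$\Omega\subset B_R$. Since $u\in H_0^1(\Omega)$ vanishes quasi-everywhere
outside $\Omega$, the set $B_R\setminus\Omega$ has capacity zero. Conversely,
removing a set of capacity zero does not change the Dirichlet spectrum.
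\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:4}]
With Lemma \ref{lem:ball} available, we can follow Weinberger \cite{We} and
Aithal and Santhanam \cite{AS}. Let $R$ be the radius of $\Omega^\star$. We have
$(\Theta z')'=(b-\gamma_N)\Theta z$, and $\Theta z'$ vanishes at $0$ and $R$.
As in Lemma \ref{lem:g}, it follows that $z'>0$ on $(0,R)$. Extend $z$ by the
constant $z(R)$. Choose $a$ by Theorem \ref{thm:cm} so that
$\int_\Omega z\tau_k\,dx=0$ for all $k$. Summing the Rayleigh inequalities for
the functions $z\tau_k$ gives
\begin{equation}\label{eq:neu}
(\mu_1(\Omega)-\gamma_N)\int_\Omega z^2\,dx\le\int_\Omega D\,dx,\qquad
D=z'^2+(b-\gamma_N)z^2 .
\end{equation}

The function $D$ is continuous, and $\int_{B_R}D\,dx=0$. We claim that $D$ is
strictly decreasing. For $r\ge R$ this follows from (\ref{eq:bprime}). For
$r<R$, equation (\ref{eq:ode}) gives
$$
D'=-2hz'^2+4(b-\gamma_N)zz'+b'z^2\le\Bigl(\frac{2b^2}h+b'\Bigr)z^2 .
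$$
The right side is negative, because
$$
-\tfrac12hb'-b^2=\frac{(p+q)^2}{\sinh^2r}
+\frac{3q(p+q)}{\sinh^2r\cosh^2r}-\frac{q^2}{\cosh^2r}>0 .
$$
Since $|\Omega|=|B_R|$, it follows that
$\int_\Omega D\,dx\le\int_{B_R}D\,dx=0$, with equality only if $\Omega$ and
$B_R$ differ by a null set. For a Lipschitz domain this means $\Omega=B_R$. The
theorem now follows from (\ref{eq:neu}) and Lemma \ref{lem:ball}.
\end{proof}

\begin{rem}
The proofs of the bounds $\lambda_2(\Omega)\le\gamma_D$ and
$\mu_1(\Omega)\le\gamma_N$ do not use Theorem \ref{thm:1}. That theorem enters
through Lemma \ref{lem:ball}, which shows that balls attain the bounds.
\end{rem}

\end{document}
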